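\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathcal]{eucal}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\PSh}{PSh}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

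\title[Embedding Calculus and Simple Homotopy]{Embedding Calculus and the Simple Homotopy Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Disc-presheaf of a closed smooth manifold, which determines its configuration spaces and its factorization homology, does not determine its simple homotopy type. In every dimension at least five, infinitely many simple homotopy types share a single Disc-presheaf.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This article concerns the question of whether the configuration spaces of a closed manifold, together with the natural maps between them, determine its simple homotopy type. We show that they do not. Recall that these spaces and maps are recorded by the \emph{Disc-presheaf} $E_M=\Emb(-,M)$ of a smooth $d$-manifold $M$, a presheaf on the $\infty$-category of finite disjoint unions of copies of $\R^d$. It is through $E_M$ that a manifold enters both embedding calculus \cite{GW,BW} and factorization homology \cite{AF}.

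Let us explain why one might have expected a positive answer. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent but not simple homotopy equivalent, and Longoni and Salvatore \cite{LS} found that their configuration spaces distinguish them. Naef and Safronov \cite{NS} proved a general statement in this direction: an equivalence $\varphi:E_{M'}\to E_M$ has an underlying homotopy equivalence $|\varphi|:M'\to M$, and the Dennis trace of the Whitehead torsion of $|\varphi|$ vanishes. Their argument involves configurations of at most two points, and it leaves open whether larger configurations recover the rest of the torsion. Our main result settles this.

\begin{theorem}
\label{thm: main}
For every $d\geq 5$ there are closed connected smooth $d$-manifolds $M_1,M_2,M_3,\dots$, no two of which are simple homotopy equivalent, such that
\[
E_{M_1}\simeq E_{M_2}\simeq E_{M_3}\simeq\cdots.
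\]
If $d$ is odd, they can be taken to be orientable.
\end{theorem}

These are equivalences of the full presheaves, with no bound on the number of discs and no localization. Since homeomorphisms are simple \cite{Cha}, the $M_i$ are also distinct as topological manifolds.

We can say which torsions go undetected. If $G$ is a finite abelian group, a class in $K_1(\Z G)$ consists of its determinant, which is a unit of $\Z G$, and a remainder in the group $SK_1(\Z G)$ of classes of determinant one. The lens spaces above are told apart by the determinant. Theorem \ref{thm: main} is deduced from the following result about the remainder.

\begin{theorem}
\label{thm: realization}
Let $M$ be a closed connected smooth manifold of dimension $d\geq5$ with orientation character $w$. Let $S(M)\subset\Wh(\pi_1M)$ be the subgroup generated by the elements
\[
j_*\bigl(x-(-1)^d\,\overline x\bigr),
\]
where $j:G\to\pi_1M$ is a homomorphism from a finite abelian group, $x\in SK_1(\Z G)$, and the bar is the involution twisted by $w\circ j$. Then every element of $S(M)$ is the torsion $\tau(|\varphi|)$ of an equivalence $\varphi:E_{M'}\to E_M$, for some closed smooth manifold $M'$.
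\end{theorem}

The proof is a local-to-global argument over $\operatorname{Spec}\Z$. A matrix of determinant one over $\Z G$ need not be a product of elementary matrices, but it becomes one after inverting the primes that divide $|G|$, and also after inverting all the other primes. Elementary matrices over $\Z G$ are realized by diffeomorphisms, namely handle slides. An elementary matrix with denominators is realized by a \emph{root} of a handle slide, which makes sense as an automorphism of a localization of the Disc-presheaf. The two factorizations thus give automorphisms of two complementary localizations. These agree rationally, because $K_2$ of a number field is torsion, and so they glue to an automorphism of the presheaf itself.

Theorem \ref{thm: main} has consequences for configuration spaces, spaces of embeddings and factorization homology, which we spell out in Remarks \ref{rem: emb} and \ref{rem: fact}.

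\subsection{Future Directions}
The torsions produced by Theorem \ref{thm: realization} all have finite order. We do not determine the full set of torsions of equivalences $E_{M'}\to E_M$; in view of \cite{NS}, it is natural to compare it with the kernel of the cyclotomic trace. Our method gives no examples in dimension four. It also gives no orientable examples of even dimension, since $S(M)=0$ in that case by Proposition \ref{prop: Kfacts}(3).

\subsection{Organization of the paper}
Section \ref{sec: matrices} treats matrices of determinant one, first algebraically and then in relation to handle slides. Section \ref{sec: disc} recalls Disc-structures and the gluing theorem of Krannich and Kupers. Section \ref{sec: presheaves} combines the two to prove Theorems \ref{thm: realization} and \ref{thm: main}. The lemmas on roots of automorphisms do not involve manifolds, and are collected in Appendix \ref{sec: app}.

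\subsection{Related Work}
The survey \cite{Kup} discusses the general problem of what $E_M$ remembers about $M$. Knudsen and Kupers \cite{KnK} showed that it forgets the smooth structure of a closed simply connected $4$-manifold. Krannich, Kupers and Mezher \cite{KKM} determined which exotic spheres of dimension $d\not\equiv1 \pmod 4$ are detected by the \emph{truncations} of the presheaf; their argument, which uses the finite residual of a mapping class group, is also arithmetic in nature. In both papers the manifolds being compared are homeomorphic. Krannich and Kupers \cite{KK} proved that the Disc-structure space of a spin manifold of dimension at least five is not contractible, and we rely on their gluing theorem.

Several ingredients are classical. The relation between $SK_1(\Z G)$ and $K_2$ of localizations is a main theme of \cite{Oli}. That handle slides obey the Steinberg relations is a basic idea of \cite{HW}; we prove the form of it that we need. Gluing localizations of spaces goes back to Sullivan \cite{Sul}, and unipotent self-equivalences of a single space were studied in \cite{DZ,Mar}. The use of a circle factor to make all self-equivalences simple follows Nagy, Nicholson and Powell \cite{NNP}. The group in Section \ref{subsec: proof} is a kernel of Stallings--Bieri type; compare \cite{FM} for finitely presented groups with infinitely many conjugacy classes of finite subgroups.

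\subsection{Conventions}
\begin{itemize}
\item Manifolds are smooth, and $d\geq5$ throughout. $\Fr(M)$ is the frame bundle of $M$, and $\Diff_\partial(M)$ is the group of diffeomorphisms that are the identity near $\partial M$.
\item Presheaves take values in the $\infty$-category of spaces. Limits, colimits and mapping spaces are homotopical.
\item The torsion $\tau(f)$ of a homotopy equivalence lies in the Whitehead group of the target. We use the composition and sum formulas \cite[\S\S22--23]{Coh}.
\item Given $w:G\to\{\pm1\}$, the involution $x\mapsto\overline x$ of $\Wh(G)$ is conjugate transposition with respect to $h\mapsto w(h)h^{-1}$.
\item An automorphism $\alpha$ of an abelian group is \emph{unipotent} if $\alpha-1$ is nilpotent. We write $[a,b]=aba^{-1}b^{-1}$.
\end{itemize}

\section{Matrices of determinant one}
\label{sec: matrices}
In this section no presheaves appear. We factor a matrix of determinant one locally, realize elementary matrices by diffeomorphisms, and compute the torsion of a homotopy equivalence that realizes a given matrix. We fix a finite abelian group $G$ and write $\Lambda=\Z G$.

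\subsection{Local factorizations}
Let $A$ be a commutative ring and $n\geq3$.

\begin{definition}
The \textbf{Steinberg group} $\St_n(A)$ has generators $x_{ij}(a)$, for $1\le i\neq j\le n$ and $a\in A$, and relations
\begin{align*}
x_{ij}(a)x_{ij}(b)&=x_{ij}(a+b),\\
[x_{ki}(a),x_{ij}(b)]&=x_{kj}(ab) &&(k\neq j),\\
[x_{kl}(a),x_{ij}(b)]&=1 &&(k\neq j,\ l\neq i).
\end{align*}
\end{definition}

Sending $x_{ij}(a)$ to the elementary matrix $e_{ij}(a)$ defines a homomorphism $\St_n(A)\to SL_n(A)$. In the colimit over $n$, its kernel is $K_2(A)$ and its cokernel is $SK_1(A)$. We need the following known facts.

\begin{proposition}
\label{prop: Kfacts}
\begin{enumerate}
\item $SK_1(A)=0$ if $A$ is semilocal \cite{Bas}, or if $A=\mathcal O_F[1/m]$ for a number field $F$ \cite{BMS}.
\item $K_2(F)$ is a torsion group for every number field $F$ \cite{Gar}.
\item The Whitehead group of a finite group is finitely generated. For $G$ finite abelian, $SK_1(\Z G)$ is finite and injects into $\Wh(G)$ \cite{Oli}, and the untwisted involution of $\Wh(G)$ is the identity \cite{Bak}.
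\item $SK_1(\Z[(\Z/3)^2])=0$ and $SK_1(\Z[(\Z/3)^3])\cong(\Z/3)^3$ \cite{ADOS}.
\end{enumerate}
\end{proposition}

Let $R_1=\Z[1/|G|]$, and let $R_2\subset\Q$ be the ring of fractions with denominator prime to $|G|$. Then
\begin{equation}
\label{eq: cover}
R_1\cap R_2=\Z,\qquad R_1+R_2=\Q.
\end{equation}

\begin{lemma}
\label{lem: factor}
Let $x\in SK_1(\Lambda)$. For some $n\geq3$, there are a matrix $g\in SL_n(\Lambda)$ representing $x$ and lifts $u_1\in\St_n(R_1G)$ and $u_2\in\St_n(R_2G)$ of $g$ such that $u_1u_2^{-1}$ has finite order in $\St_n(\Q G)$.
\end{lemma}
\begin{proof}
The ring $R_1G$ is a finite product of rings of cyclotomic integers with $|G|$ inverted. The ring $R_2G$ is finite over the semilocal ring $R_2$, hence semilocal. By Proposition \ref{prop: Kfacts}(1), a representative $g$ of $x$ lifts to elements $u_1,u_2$ of the stable Steinberg groups of these rings. Then $u_1u_2^{-1}$ lies in $K_2(\Q G)$, which is torsion because $\Q G$ is a finite product of number fields. The two lifts and a relation $(u_1u_2^{-1})^m=1$ all exist at some finite stage $n$.
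\end{proof}

\subsection{Elementary matrices as handle slides}
\label{subsec: slides}
Let $N$ be a compact connected $d$-manifold with $\pi_1N=G$, built from handles of index at most $2$. The dual handles have index at least $3$, so $\partial N$ is connected and $\pi_1\partial N=G$. We choose the base point on $\partial N$. For $n\geq3$, set
\[
K=N\,\natural\,\bigl(\natural^n S^2\times D^{d-2}\bigr),\qquad
Z=N\,\#\,\bigl(\#^n S^2\times S^{d-2}\bigr),\qquad
Y=N\cup_{\partial N}Z.
\]
The closed manifold $Y$ is the double of $K$. Thus $N\subset K\subset Y$, the manifold $Y$ retracts onto $K$, and it is obtained from $K$ by attaching handles of index at least $d-2\geq3$. All of these manifolds have fundamental group $G$. If $a_i$ denotes the class of the $i$-th copy of $S^2$, joined to the base point by a path in $Z$, then
\begin{equation}
\label{eq: pi2}
\pi_2Y=\pi_2K=\pi_2N\oplus\Lambda a_1\oplus\dots\oplus\Lambda a_n,\qquad \pi_2(Y,N)=\Lambda^n.
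\end{equation}

\begin{proposition}
\label{prop: slides}
There is a homomorphism $\sigma:\St_n(\Lambda)\to\pi_0\Diff_\partial(Z)$ such that $\sigma(x_{ij}(\lambda))$ acts on $\Lambda a_1\oplus\dots\oplus\Lambda a_n\subset\pi_2Z$ by the matrix $e_{ij}(\lambda)$.
\end{proposition}
\begin{proof}
The manifold $Z$ is obtained from $N$ by surgery on standard framed circles $c_j:S^1\times D^{d-1}\to D_j$, lying in disjoint discs $D_1,\dots,D_n$. Let $Z_j$ be the result of performing all of these surgeries except the $j$-th, and put $L_j=\bigoplus_{i\neq j}\Lambda a_i\subset\pi_2Z_j$. We move base points into $D_j$ along the path chosen for $a_j$.

Taking the derivative along the core circle gives a map
\[
\Emb(S^1\times D^{d-1},\operatorname{int}Z_j)\longrightarrow\Map(S^1,\Fr(Z_j)).
\]
It is an isomorphism on fundamental groups at $c_j$. Indeed, the target is equivalent to the space of immersions by Smale--Hirsch theory, and a generic two-parameter family of circles in a manifold of dimension at least $5$ has no double points. The tangent bundle is trivial on the spheres $a_i$, and $\pi_2GL_d(\R)=0$, so $L_j$ lifts uniquely to $\pi_2\Fr(Z_j)$. The inclusion of based loops into free loops now gives a homomorphism
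\[
L_j\longrightarrow\pi_2\Fr(Z_j)\longrightarrow\pi_1\bigl(\Emb(S^1\times D^{d-1},\operatorname{int}Z_j),c_j\bigr).
\]
Extend a loop of embeddings to an ambient isotopy of $Z_j$ relative to the boundary. The end of the isotopy fixes the image of $c_j$ pointwise, so it induces a diffeomorphism of $Z$. This defines a homomorphism
\[
T_j:L_j\longrightarrow\pi_0\Diff_\partial(Z).
\]

Elements of $\Diff_\partial(Z)$ act trivially on $\pi_1Z=\pi_1\partial N$, hence $\Lambda$-linearly on $\pi_2Z$. To compute the action of $T_j(v)$, use the trace of the $j$-th surgery to identify $\pi_2Z$ with $\pi_2(Z_j\cup_{c_j}e^2)$. The classes $a_i$ with $i\neq j$ are fixed, since our diffeomorphism of $Z_j$ is isotopic to the identity. The class $a_j$ is the union of $e^2$ with a disc in $D_j$ spanning the circle. The isotopy changes this disc, up to homotopy relative to its boundary, by the track of the circle. Therefore $a_j\mapsto a_j\pm v$, and we normalize $T_j$ so that the sign is $+$. Define
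\[
\sigma(x_{ij}(\lambda))=T_j(\lambda a_i).
\]
This class acts by $e_{ij}(\lambda)$, and it remains to verify the relations.

We claim that for distinct $k,l$, both different from $j$, and for $v\in L_j$,
\begin{equation}
\label{eq: conj}
T_l(\mu a_k)\,T_j(v)\,T_l(\mu a_k)^{-1}=T_j\bigl(e_{kl}(\mu)v\bigr).
\end{equation}
The class $\mu a_k$ comes from the complement of the $j$-th connected summand. The loop of embeddings and the ambient isotopy that define $T_l(\mu a_k)$ can therefore be chosen in that complement. The resulting diffeomorphism also defines a diffeomorphism $\psi$ of $Z_j$ which is the identity on $D_j$. By the previous paragraph, applied to $Z_j$ in place of $Z$, it acts on $L_j$ by $e_{kl}(\mu)$. It also preserves the homotopy class of the path from $\partial N$ to $D_j$: before the $l$-th surgery it is isotopic to the identity relative to $\partial N\cup D_j$, and this surgery does not change the fundamental groupoid. Hence $\psi$ carries the loop of embeddings associated to $v$ to the one associated to $e_{kl}(\mu)v$. Conjugating the ambient isotopy by $\psi$ proves \eqref{eq: conj}.

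Since $T_j$ is a homomorphism, the first Steinberg relation holds, and so does the third when $l=j$. All of the remaining relations are instances of \eqref{eq: conj} with $v=\lambda a_i$.
\end{proof}

Extending by the identity, we regard $\sigma$ as taking values in the group of isotopy classes of diffeomorphisms of $Y$ relative to $N$.

\subsection{The torsion of a self-equivalence of the double}

\begin{lemma}
\label{lem: torsion}
Let $f:Y\to Y$ be a homotopy equivalence which is the identity on $N$ and acts on $\pi_2(Y,N)=\Lambda^n$ by a matrix with class $x\in\Wh(G)$. Then $\tau(f)=x-(-1)^d\overline x$.
\end{lemma}
\begin{proof}
Let $C$ be the based $\Lambda$-chain complex of the handle decomposition of $Y$. The handles of $K$ span a subcomplex $C'$ in degrees at most $2$, and the other handles span a graded module $C''$ in degrees at least $d-2\geq3$. Because $Y$ retracts onto $K$, the map $H_2(C')\to H_2(C)$ is injective, so the differential $C_3\to C_2$ is zero. Thus $C=C'\oplus C''$ as a complex, and the dual complex $C^{d-*}$ splits in the same degrees. Chain maps between complexes that split in this way are direct sums, and homotopic maps have homotopic summands.

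In particular $f$ induces $f'\oplus f''$, and $\tau(f)=\tau(f')+\tau(f'')$. The map $f'$ is the identity on the subcomplex belonging to $N$. On the quotient, which is $\Lambda^n$ in degree $2$, it is the given matrix. So $\tau(f')=x$.

Let $D:C^{d-*}\to C$ be the Poincar\'e duality equivalence. As $f$ is the identity on $\pi_1$ and preserves the twisted fundamental class up to sign, we have $f_\#Df^\#\simeq\pm D$. On the summand $D'':(C')^{d-*}\to C''$, this reads $f''D''(f')^{d-*}\simeq\pm D''$. Taking torsions gives
\[
\tau(f'')=-\tau\bigl((f')^{d-*}\bigr)=-(-1)^d\,\overline{\tau(f')}.\qedhere
\]
\end{proof}

\section{The Disc-structure construction}
\label{sec: disc}
This section summarizes what we need from \cite{KK}, and records how Whitehead torsion behaves in that setting.

\subsection{Disc-presheaves}
Let $\Disc_d$ be the $\infty$-category of manifolds $\sqcup_k\R^d$, $k\geq0$, and smooth embeddings.

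\begin{definition}
The \textbf{Disc-presheaf} of a $d$-manifold $M$ is the presheaf $E_M=\Emb(-,\operatorname{int}M)$ on $\Disc_d$. The \textbf{underlying space} of a presheaf $X$ is the homotopy quotient $|X|=X(\R^d)_{hO(d)}$.
\end{definition}

The space $E_M(\sqcup_k\R^d)$ is equivalent to the framed configuration space, that is, to the restriction of the bundle $\Fr(M)^k\to M^k$ to the ordered configuration space $\Conf_k(M)$. In particular $|E_M|\simeq M$.

\subsection{Gluing}
Disjoint union induces the Day convolution product $\otimes$ on $\PSh(\Disc_d)$. If $V$ is a compact $d$-manifold, then $E_{\partial V\times I}$ is an algebra for this product and $E_V$ is a right module over it. For a closed manifold $M=V\cup_{\partial V}V'$ one has $E_M\simeq E_V\otimes_{E_{\partial V\times I}}E_{V'}$.

\begin{definition}
A \textbf{Disc-structure} on $V$ is a compact manifold $V_1$ with boundary identified with $\partial V$, together with an equivalence $\varphi:E_{V_1}\to E_V$ of right $E_{\partial V\times I}$-modules. \textbf{Gluing on} $V'$ turns it into the Disc-structure $(V_1\cup V',\varphi\otimes\id)$ on $M$.
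\end{definition}

On a closed manifold $M$, a Disc-structure is just a closed manifold $M'$ with an equivalence of presheaves $E_{M'}\to E_M$. Disc-structures on $V$ form a space $S^{\Disc}_\partial(V)$. The following is proved in Section 5 of \cite{KK}, as part of the tangential $2$-type invariance of this space (Theorem A there).

\begin{theorem}[Krannich--Kupers]
\label{thm: KK}
If $M=V\cup V'$ is obtained from $V$ by attaching handles of index at least $3$, then gluing on $V'$ is an equivalence $S^{\Disc}_\partial(V)\to S^{\Disc}_\partial(M)$. In particular, for each automorphism $\gamma$ of $E_M$ there are a Disc-structure $(V_1,\varphi)$ on $V$ and a diffeomorphism $h:V_1\cup V'\to M$ such that $\gamma\circ E_h\simeq\varphi\otimes\id$.
\end{theorem}

\begin{lemma}
\label{lem: gluetorsion}
For any decomposition $M=V\cup V'$ and any Disc-structure $(V_1,\varphi)$ on $V$, the torsion of $|\varphi\otimes\id|$ is the image of $\tau(|\varphi|)$ under the map induced by $V\subset M$.
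\end{lemma}
\begin{proof}
If $X$ and $X'$ are contractible on the empty manifold, then $(X\otimes X')(\R^d)\simeq X(\R^d)\sqcup X'(\R^d)$. So on such presheaves the functor $|-|$ takes $\otimes$ to disjoint union. It also preserves colimits. It therefore takes $E_{\partial V\times I}$-modules to spaces under $\partial V$, and relative tensor products to pushouts. Thus $|\varphi|$ is represented by a homotopy equivalence $V_1\to V$ that is the identity on the boundary, and $|\varphi\otimes\id|\simeq|\varphi|\cup\id_{V'}$. Now apply the sum formula.
\end{proof}

\section{The passage to presheaves}
\label{sec: presheaves}
We now prove Theorems \ref{thm: realization} and \ref{thm: main}. The essential step is Proposition \ref{prop: automorphism}, which realizes a matrix of determinant one by an automorphism of $E_Y$.

\subsection{Automorphisms of the presheaf of the double}
We keep the notation of Section \ref{subsec: slides}. Our first task is to pass to universal covers, so that Appendix \ref{sec: app} applies.

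The map $E_N\to E_Y$ is objectwise an equivalence on fundamental groupoids. Indeed, removing diagonals of codimension $d$ does not affect fundamental groupoids, so it suffices to consider $\Fr(N)\to\Fr(Y)$. The relative homotopy groups of this map are those of $(Y,N)$, so it is $1$-connected. It is injective on $\pi_1$ because $\pi_2(Y,N)$ is generated by the translates of the spheres $a_i$, which lift to $\Fr(Y)$.

Let $B$ be the objectwise $1$-truncation of $E_N$, and let $\cI$ be its $\infty$-category of elements. Taking fibers gives an equivalence $\PSh(\Disc_d)_{/B}\simeq\PSh(\cI)$ \cite[5.1.6.12]{Lur}. By the previous paragraph, the space of maps $E_Y\to B$ under $E_N$ is contractible. Hence $E_N\to E_Y$ corresponds to a map $A\to X$ of presheaves on $\cI$. Their values are the universal covers of the components of the framed configuration spaces of $N$ and $Y$. For the same reason, automorphisms of $X$ under $A$ are the same as automorphisms of $E_Y$ under $E_N$. As in the appendix, we write $\Gamma(X)$ for the group of their homotopy classes. Proposition \ref{prop: slides} gives a homomorphism
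\[
\rho:\St_n(\Lambda)\longrightarrow\Gamma(X).
\]

Let $W=(\Q G)^n$, viewed as a rational representation of $\St_n(\Lambda)$, and let $W^\vee$ be its dual.

\begin{definition}
An action of $\St_n(\Lambda)$ on an abelian group $P$ is \textbf{tame} if each generator $x_{ij}(\lambda)$ acts unipotently, and $P\otimes\Q$ has a finite invariant filtration whose quotients are subquotients of the representations $(W\oplus W^\vee)^{\otimes r}$, $r\geq0$.
\end{definition}

Tameness passes to invariant subgroups, quotients and extensions. The trivial action on a finitely generated group is tame.

\begin{lemma}
\label{lem: tame}
The action of $\St_n(\Lambda)$ on $\pi_qX(b)$ is tame for every object $b$ of $\cI$ and every $q\geq2$.
\end{lemma}
\begin{proof}
The group in question is $\pi_q$ of a framed configuration space of $Y$, based at a configuration in $N$. Diffeomorphisms that fix $N$ pointwise act on the fibration that forgets the frames, trivially on its fiber $GL_d(\R)^k$. They also act on the fibrations $\Conf_{k+1}(Y)\to\Conf_k(Y)$. By the long exact sequences, it suffices to treat $\pi_qF$, where $F$ is the universal cover of the complement in $Y$ of finitely many points of $N$.

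We first consider homology. Our diffeomorphisms lift to the closed manifold $\widetilde Y$ so as to fix $\widetilde N$ pointwise, and the lifts preserve orientation. The homology of $\widetilde Y$ lies in degrees $0$, $2$, $d-2$ and $d$. By \eqref{eq: pi2} and Proposition \ref{prop: slides}, $H_2\widetilde Y$ is the sum of a trivial representation and the standard representation $\Lambda^n$. By Poincar\'e duality, $H_{d-2}\widetilde Y$ is its $\Z$-linear dual. The action on $H_*(\widetilde Y,F)$ is trivial. So each $H_qF$ is tame.

A self-equivalence of a simply connected space which is unipotent on each homology group is unipotent on each homotopy group; this is the homological criterion for nilpotence \cite[\S II.2]{HMR}, applied to the mapping torus. This gives the first condition for $\pi_qF$. For the second, recall that the rational Hurewicz map embeds $\pi_qF\otimes\Q$ in $H_{q-1}(\Omega F;\Q)$. By the Eilenberg--Moore spectral sequence, the latter has a natural finite filtration whose quotients are subquotients of tensor powers of $H_*(F;\Q)$.
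\end{proof}

\begin{proposition}
\label{prop: automorphism}
Let $x\in SK_1(\Lambda)$, and choose $n$ as in Lemma \ref{lem: factor}. Then there is an automorphism $\gamma$ of $E_Y$ with $\tau(|\gamma|)=x-(-1)^d\overline x$.
\end{proposition}
\begin{proof}
Let $g,u_1,u_2$ be as in Lemma \ref{lem: factor}, and put $z=u_1u_2^{-1}\in\St_n(\Q G)$. By Lemmas \ref{lem: tame} and \ref{lem: extend}, $\rho$ induces homomorphisms
\[
\rho_R:\St_n(RG)\longrightarrow\Gamma(X_R),\qquad R=R_1,\ R_2,\ \Q,
\]
which are compatible with rationalization.

We claim that $\rho_\Q(z)=1$. On each group $\pi_qX(b)\otimes\Q$, the element $x_{ij}(\lambda/m)$ acts by the unique unipotent $m$-th root of the operator $x_{ij}(\lambda)$, namely by
\begin{equation}
\label{eq: exp}
\exp\Bigl(\tfrac1m\log x_{ij}(\lambda)\Bigr).
\end{equation}
This is a polynomial in $x_{ij}(\lambda)$, so it preserves every $\St_n(\Lambda)$-invariant subspace. Its formation commutes with subquotients, duals and tensor products, and on $W$ it is the matrix $e_{ij}(\lambda/m)$. Write $z$ as a word in the generators. Since $z$ maps to the identity matrix, the same word in the operators \eqref{eq: exp} is the identity on $W$, and hence on every subquotient of $(W\oplus W^\vee)^{\otimes r}$. By Lemma \ref{lem: tame}, $\rho_\Q(z)$ is therefore unipotent. It also has finite order, so it is trivial by the uniqueness of roots in Lemma \ref{lem: roots}.

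Thus $\rho_{R_1}(u_1)$ and $\rho_{R_2}(u_2)$ have the same rationalization. By \eqref{eq: cover} and Lemma \ref{lem: fracture}, they are the localizations of an element $\gamma\in\Gamma(X)$. We view $\gamma$ as an automorphism of $E_Y$ under $E_N$. Then $|\gamma|$ is represented by a homotopy equivalence of $Y$ that is the identity on $N$. It remains to find its action on
\[
\pi_2(Y,N)=\pi_2\Fr(Y)/\pi_2\Fr(N)=\Lambda^n.
\]
After tensoring with $\Q$ this is the action of $\rho_\Q(u_1)$ on $W$, which is $g$ by \eqref{eq: exp}. Since $\Lambda^n$ is torsion-free, $|\gamma|$ acts by $g$, and Lemma \ref{lem: torsion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: realization}]
Consider first a single generator $j_*(x-(-1)^d\overline x)$. Because $d\geq5$, general position lets us embed a presentation $2$-complex of $G$ in $M$ so that the inclusion induces $j$. Let $N\subset M$ be a regular neighborhood of it. Then $N$ is built from handles of index at most $2$, and its orientation character is $w\circ j$. Choose $n$ as in Lemma \ref{lem: factor} and form $K$ and $Y$. Since $S^2\times D^{d-2}$ embeds in a disc, the inclusion of $N$ extends to an embedding $K\subset M$.

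Let $\gamma$ be as in Proposition \ref{prop: automorphism}. The manifold $Y$ is obtained from $K$ by attaching handles of index at least $3$, so Theorem \ref{thm: KK} shows that $\gamma$ comes from a Disc-structure $(K_1,\varphi)$ on $K$. Diffeomorphisms are simple and $\pi_1K=\pi_1Y=G$, so Lemma \ref{lem: gluetorsion} gives $\tau(|\varphi|)=x-(-1)^d\overline x$. Now glue on $M\setminus\operatorname{int}K$ in place of $Y\setminus\operatorname{int}K$. By Lemma \ref{lem: gluetorsion} again, the resulting Disc-structure on $M$ has torsion $j_*(x-(-1)^d\overline x)$.

The set of generators is closed under negation, so it remains to realize sums. Suppose that $f:M'\to M$ underlies an equivalence of presheaves. It identifies fundamental groups and orientation characters. Apply the case just proved to $M'$ and $f_*^{-1}\circ j$, and compose the two equivalences. The composite has torsion $\tau(f)+j_*(x-(-1)^d\overline x)$, and we conclude by induction.
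\end{proof}

\subsection{Applications}
Before deducing Theorem \ref{thm: main}, we describe what it says about the invariants that factor through $E_M$.

\begin{remark}
\label{rem: emb}
The ordered and unordered configuration spaces of $M$ are homotopy quotients of $E_M(\sqcup_k\R^d)$. So for each $k$, the manifolds $M_i$ have homotopy equivalent configuration spaces of $k$ points. More is true. If $L$ is a manifold of dimension at least $d+3$, then $\Emb(M,L)$ is equivalent to the space of maps $E_M\to\Emb(-,L)$ of presheaves on $\Disc_d$, by the convergence of embedding calculus \cite{GW,GK,BW}. Hence the weak homotopy type of $\Emb(M_i,L)$ is independent of $i$.
\end{remark}

\begin{remark}
\label{rem: fact}
The factorization homology of $M$ with coefficients in a $\Disc_d$-algebra $\mathcal A$, valued in a presentably symmetric monoidal $\infty$-category, is the coend $E_M\otimes_{\Disc_d}\mathcal A$ \cite{AF}. The manifolds $M_i$ therefore have the same factorization homology, naturally in $\mathcal A$. So although the simple homotopy type of a manifold is obtained by gluing together contractible pieces, no choice of coefficients recovers it.
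\end{remark}

\subsection{Proof of main theorem}
\label{subsec: proof}
A homotopy equivalence $M'\to M$ with nonzero torsion does not rule out a simple one. We need a manifold whose self-equivalences are all simple, and for which $S(M)$ meets infinitely many orbits of $\Aut(\pi_1M)$.

Let $\Phi=\Z/3*\Z$, let $t$ generate the second free factor, and let $\chi:\Phi\to\Z$ be the retraction onto that factor. Define
\[
\pi=\bigl\{(h_1,h_2,h_3)\in\Phi^3:\ \chi(h_1)+\chi(h_2)+\chi(h_3)=0\bigr\}.
\]
A subgroup of a finite product of finitely presented groups which surjects onto every pair of factors is finitely presented \cite[Theorem A]{BHMS}. So $\pi$ is finitely presented. It has trivial center, since it surjects onto each factor and $\Phi$ has trivial center.

If $d$ is odd, let $\pi'=\pi$ with the trivial orientation character. If $d$ is even, let $\pi'=\pi\times\{\pm1\}$ with the second projection as orientation character. Since $d-1\geq4$, there is a closed connected $(d-1)$-manifold $P$ with this fundamental group and orientation character. Set
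\[
M=P\times S^1,\qquad \Pi=\pi_1M=\pi'\times\Z.
\]

\begin{lemma}
\label{lem: simple}
Every homotopy equivalence $f:M\to M$ is simple.
\end{lemma}
\begin{proof}
The center of $\Pi$ is the product of the factor $\Z$ with a finite group. Hence $f_*$ preserves the generator of $\Z$ up to inversion and an element of finite order. It follows that the second component of $f$ is homotopic to $(p,\theta)\mapsto\pm\theta+u(p)$, for some smooth $u:P\to S^1=\R/\Z$. Precompose $f$ with the inverse of the diffeomorphism $(p,\theta)\mapsto(p,\pm\theta+u(p))$. After a homotopy, we may then assume that $f(p,\theta)=(f_\theta(p),\theta)$. Passing to infinite cyclic covers shows that the $f_\theta$ are homotopy equivalences, and they are homotopic to one another. Let $\tau_0\in\Wh(\Pi)$ be the image of their common torsion. Write $S^1$ as two arcs meeting in two points. The sum formula gives $\tau(f)=2\tau_0-2\tau_0=0$.
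\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\Pi_r$ be the quotient of $\Pi$ by the intersection of all normal subgroups of index at most $r$. It is finite, and every finite quotient of $\Pi$ factors through some $\Pi_r$. The subgroups
\[
J_r=\ker\bigl(\Wh(\Pi)\to\Wh(\Pi_r)\bigr)
\]
form a descending chain and are invariant under $\Aut(\Pi)$. By Proposition \ref{prop: Kfacts}(3), $S(M)$ is a torsion group and $\Wh(\Pi_r)$ is finitely generated, so $S(M)\cap J_r$ has finite index in $S(M)$. By Lemma \ref{lem: quotients} below, these indices are unbounded. So for infinitely many $r$ there is an element of $S(M)$ in $J_r\setminus J_{r+1}$. We obtain elements $\tau_1,\tau_2,\ldots\in S(M)$ lying in pairwise distinct orbits of $\Aut(\Pi)$.

By Theorem \ref{thm: realization}, there are closed manifolds $M_i$ and equivalences $E_{M_i}\to E_M$ whose underlying maps $f_i:M_i\to M$ have torsion $\tau_i$. Suppose that $h:M_i\to M_k$ is a simple homotopy equivalence. Choose $f:M\to M$ with $f\circ f_i\simeq f_k\circ h$. Then $f$ is simple by Lemma \ref{lem: simple}, and so
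\[
\tau_k=\tau(f_k\circ h)=\tau(f\circ f_i)=f_*\tau_i.
\]
This forces $i=k$. Finally, if $d$ is odd then $M$ is orientable, and so are the $M_i$.
\end{proof}

\begin{lemma}
\label{lem: quotients}
For every $m\geq1$ there is a finite quotient $Q$ of $\Pi$ such that the image of $S(M)$ in $\Wh(Q)$ has at least $27^m$ elements.
\end{lemma}
\begin{proof}
Let $H=(\Z/3)^3\subset\Phi^3$, and let $j_k:H\to\pi$ be conjugation by $(t^k,1,1)$. We first show that the image of $S(M)$ under the projection $\Wh(\Pi)\to\Wh(\pi)$ contains $(j_k)_*y$ for all $k$ and all $y\in SK_1(\Z H)$.

If $d$ is odd, take $x=-y$. Then $x+\overline x=-2y=y$, by parts (3) and (4) of Proposition \ref{prop: Kfacts}.

If $d$ is even, take $G=H\times\{\pm1\}$, mapped to $\Pi$ by $j_k\times\id$, and let $s\in G$ generate the second factor. Let $\epsilon_\pm:\Z G\to\Z H$ be the ring maps with $s\mapsto\pm1$. The ring $\mathbb F_2H$ is a product of fields, and elementary matrices lift along surjections. So $y$ is represented by a matrix $g$ of determinant one with $g\equiv1\pmod 2$. The matrix
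\[
1+(1+s)\,\frac{g-1}2
\]
over $\Z G$ is sent to $g$ by $\epsilon_+$ and to the identity by $\epsilon_-$. Since $(\epsilon_+,\epsilon_-)$ is injective, it has determinant one. Let $x\in SK_1(\Z G)$ be its class. The twisted involution sends $s$ to $-s$, so $\epsilon_+(x-\overline x)=y-\overline{\epsilon_-x}=y$. As $\epsilon_+$ is induced by the projection $G\to H$, this proves the assertion.

Now map $\Phi$ onto the wreath product $(\Z/3)^m\rtimes\Z/m$, with $t$ acting by the cyclic shift. Let $Q$ be the image of $\pi$ in the product of three copies of this group. It is an extension
\[
1\longrightarrow U\longrightarrow Q\longrightarrow\Delta\longrightarrow1,
\]
where $U=((\Z/3)^m)^3$ and $\Delta=\{v\in(\Z/m)^3: v_1+v_2+v_3=0\}$. Each $v\in(\Z/m)^3$ selects one coordinate in each of the three factors of $U$, and so gives an inclusion $i_v:H\to U$ and a projection $p_v:U\to H$. The composite $p_v\circ i_{v'}$ is the identity if $v=v'$. Otherwise it factors through $(\Z/3)^2$, and is zero on $SK_1$ by Proposition \ref{prop: Kfacts}(4).

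In $Q$, the map $j_l$ becomes $i_{(l,0,0)}$. By the double coset formula, the transfer $\Wh(Q)\to\Wh(U)$ sends the image of $(j_l)_*y$ to
\[
\sum_{v\in\Delta}\bigl(i_{(l,0,0)+v}\bigr)_*y.
\]
Apply $(p_{(k,0,0)})_*$ to this sum. The result is $y$ if $k\equiv l\pmod m$, and zero otherwise. Consequently the elements $\sum_{l=1}^m(j_l)_*y_l$ have distinct images in $\Wh(Q)$ as the $y_l$ range over the $27$ elements of $SK_1(\Z H)$.
\end{proof}

\appendix
\section{Roots of unipotent automorphisms}
\label{sec: app}
Here we prove the three homotopy-theoretic lemmas used in Proposition \ref{prop: automorphism}. They require no finiteness hypotheses, which is why we never have to truncate the Disc-presheaf.

Fix a small $\infty$-category $\cI$ and a presheaf $A$ of simply connected spaces on it. Let $\cE$ be the $\infty$-category of presheaves of simply connected spaces under $A$. For $X\in\cE$, write $\Gamma(X)=\pi_0\Aut_{\cE}(X)$. For a subring $R\subset\Q$, let $(-)_R$ be localization with respect to $H_*(-;R)$ \cite{Bou}, applied objectwise. On a nilpotent space with abelian fundamental group, it tensors the homotopy groups with $R$. It defines a functor $\cE\to\cE$, and hence homomorphisms $\Gamma(X)\to\Gamma(X_R)\to\Gamma(X_\Q)$.

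\begin{definition}
An element of $\Gamma(X)$ is \textbf{unipotent} if it acts unipotently on $\pi_qX(b)$ for each object $b$ of $\cI$ and each $q\geq2$. The exponent may depend on $b$ and $q$.
\end{definition}

\begin{lemma}
\label{lem: roots}
Suppose that $X\in\cE$ is objectwise $R$-local, and let $m\geq1$ be invertible in $R$. Then $\alpha\mapsto\alpha^m$ is a bijection from the set of unipotent elements of $\Gamma(X)$ to itself.
\end{lemma}
\begin{proof}
Let $C$ be one of the additive groups $\Z$ and $R$. A based map $BC\to B\Aut_\cE(X)$ is the same as a factorization
\[
A\times BC\longrightarrow T\longrightarrow BC
\]
of the projection through a presheaf $T$, together with an identification in $\cE$ of the fiber with $X$. We have $\pi_1T(b)=C$ and $\pi_qT(b)=\pi_qX(b)$ for $q\geq2$, with $C$ acting by monodromy. Let $\cF(C)$ be the set of based homotopy classes for which every $T(b)$ is nilpotent. Then $\cF(\Z)$ is the set of unipotent elements of $\Gamma(X)$.

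We claim that pullback along $B\Z\to BR$ is a bijection $\cF(R)\to\cF(\Z)$. Since $(B\Z)_R=BR$, we can send a family $T$ over $B\Z$ to
\[
A\times BR\longrightarrow(A\times B\Z)_R\longrightarrow T_R\longrightarrow BR.
\]
The groups $\pi_qX(b)$ are already $R$-modules, so the natural map $T\to T_R\times_{BR}B\Z$ is an isomorphism on homotopy groups. This identifies the fiber of $T_R$ with $X$, and shows that pulling back recovers $T$. Conversely, if $T'$ represents an element of $\cF(R)$, then each $T'(b)$ is nilpotent and $R$-local, and $T'\times_{BR}B\Z\to T'$ is a localization. This proves the claim.

Multiplication by $m$ on $C$ acts on $\cF(C)$ by pullback, compatibly with this bijection. On $\cF(\Z)$ it is the $m$-th power map. On $\cF(R)$ it is bijective, because $m$ is a unit of $R$.
\end{proof}

In the situation of the lemma, a unipotent element $\alpha$ has well-defined unipotent powers $\alpha^t$ for $t\in R$, with $\alpha^{s+t}=\alpha^s\alpha^t$ and $(\alpha^s)^t=\alpha^{st}$. Conjugates of unipotent elements are unipotent, and so are products of commuting ones. Uniqueness of roots therefore gives
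\begin{align}
\label{eq: rule1}
\beta\alpha^t\beta^{-1}&=(\beta\alpha\beta^{-1})^t&&\text{for all }\beta\in\Gamma(X),\\
\label{eq: rule2}
(\alpha\beta)^t&=\alpha^t\beta^t&&\text{if $\beta$ is unipotent and commutes with $\alpha$}.
\end{align}
It also shows that these powers are preserved by rationalization.

\begin{lemma}
\label{lem: extend}
Let $X\in\cE$, and let $\rho:\St_n(\Z G)\to\Gamma(X)$ be a homomorphism that sends every generator to a unipotent element. For each subring $R\subset\Q$, the formula
\[
\rho_R\bigl(x_{ij}(\lambda/m)\bigr)=\bigl(\rho(x_{ij}(\lambda))_R\bigr)^{1/m},\qquad \lambda\in\Z G,\quad 1/m\in R,
\]
defines a homomorphism $\rho_R:\St_n(RG)\to\Gamma(X_R)$. These homomorphisms are compatible with rationalization.
\end{lemma}
\begin{proof}
If $\lambda/m=\lambda'/m'$, then the two proposed values are unipotent and have the same $mm'$-th power, so they agree. The first Steinberg relation follows from \eqref{eq: rule2} after choosing a common denominator. The third follows by applying \eqref{eq: rule1} twice.

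For the second, let $\alpha,\beta,\delta\in\Gamma(X_R)$ be the images of $x_{ki}(\lambda)$, $x_{ij}(\mu)$ and $x_{kj}(\lambda\mu)$. Then $\alpha\beta\alpha^{-1}=\delta\beta$, and all powers of $\delta$ commute with all powers of $\alpha$ and $\beta$. By \eqref{eq: rule1} and \eqref{eq: rule2}, we have $\alpha\beta^t\alpha^{-1}=\delta^t\beta^t$, or equivalently $\beta^{-t}\alpha\beta^t=\delta^t\alpha$. Raising this to the power $s$ gives $\beta^{-t}\alpha^s\beta^t=\delta^{st}\alpha^s$. Hence $[\alpha^s,\beta^t]=\delta^{st}$, as required. The last assertion holds because rationalization preserves roots.
\end{proof}

\begin{lemma}
\label{lem: fracture}
Let $X\in\cE$, and let $R_1,R_2\subset\Q$ be subrings with $R_1\cap R_2=\Z$ and $R_1+R_2=\Q$. If $\gamma_1\in\Gamma(X_{R_1})$ and $\gamma_2\in\Gamma(X_{R_2})$ have the same image in $\Gamma(X_\Q)$, then they are the localizations of an element $\gamma\in\Gamma(X)$.
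\end{lemma}
\begin{proof}
The sequence $0\to\Z\to R_1\oplus R_2\to\Q\to0$ is exact, and it stays exact after tensoring with any abelian group because $\Q$ is flat. The Mayer--Vietoris sequence of homotopy groups then shows that
\[
X\longrightarrow X_{R_1}\times_{X_\Q}X_{R_2}
\]
is an equivalence under $A$. By hypothesis, the two composites $X\to X_{R_i}\xrightarrow{\gamma_i}X_{R_i}\to X_\Q$ are homotopic in $\cE$. A choice of homotopy gives a map $\gamma:X\to X$ in $\cE$ whose localizations are $\gamma_1$ and $\gamma_2$. By the five lemma, $\gamma$ is an isomorphism on all homotopy groups, and so it is an equivalence.
\end{proof}

\end{document}
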